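\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1.25in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Q{{\mathbf Q}}
\def\x{{\mathbf x}}
\def\y{{\mathbf y}}
\def\w{{\mathbf w}}
\def\v{{\mathbf v}}
\def\1{{\mathbf 1}}
\def\e{\varepsilon}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}

\begin{document}

\title[RSK for the stochastic heat equation]{The multi-layer stochastic heat equation\\ as an RSK correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the multi-layer partition functions of O'Connell and Warren, observed at a single time, determine the white noise which produced them, and we give an explicit inversion procedure. We also show that they form a diffusion process in the space variable.
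\end{abstract}

\maketitle

\section{Introduction and summary}

Let $\dot W$ be space-time white noise, and let $u(s,x;r,y)$, $s<r$, be the Green's function of the It\^o equation
\begin{equation}\label{she}
\partial_r u=\tfrac12\partial_y^2u+u\dot W,\qquad u(s,x;s,y)=\delta(x-y).
\end{equation}
We abbreviate $u(t,x,y)=u(0,x;t,y)$ and write $p(t,x,y)=(2\pi t)^{-1/2}e^{-(x-y)^2/2t}$. O'Connell and Warren \cite{ow} embedded $u$ in the sequence of partition functions
\begin{equation}\label{Zn}
Z_n(t,x,y)=p(t,x,y)^n\Big(1+\sum_{k\ge1}\int_{0<t_1<\dots<t_k<t}\int_{\R^k}R^{(n)}_k\prod_{i=1}^kW(dt_i,dx_i)\Big).
\end{equation}
Here $R^{(n)}_k$ is the $k$-point correlation function, at the points $(t_i,x_i)$, of $n$ non-intersecting Brownian bridges from $(0,x)$ to $(t,y)$. Their main theorem is that this series converges in $L^2(W)$. Lun and Warren \cite{lw} later proved that the $Z_n$ are continuous and strictly positive. Put
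$$Z_0=1,\qquad u_n=Z_n/Z_{n-1},\qquad \mathbf u_t(y)=(u_n(t,0,y),\ n\ge1).$$

The construction was modelled on the geometric RSK correspondence for the semi-discrete polymer \cite{noc}. In the dictionary proposed in \cite{ow}, the noise on $[0,t]\times\R$ is the input matrix, the halves
$$P=(\mathbf u_t(y),\ y\ge0),\qquad Q=(\mathbf u_t(-y),\ y\ge0)$$
are the two tableaux, and $\mathbf u_t(0)$ is their shape. The classical correspondence has two fundamental properties: it is a bijection, and for suitable random input the tableaux are independent given the shape. The second property was conjectured for $\mathbf u_t$ in \cite{ow}, where it is compared with Pitman's $2M-X$ theorem. In this paper we prove both.

Throughout, $t>0$ is fixed and $\sigma$-fields are completed. The convergence of \eqref{Zn} shows that $\mathbf u_t$ is a function of the noise. Our main result is the converse.

\begin{thm}\label{main}
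The random variables $Z_n(t,0,y)$, $n\ge1$, $y\in\R$, generate the $\sigma$-field of the white noise on $[0,t]\times\R$.
\end{thm}

Thus the map from the noise to $(P,Q)$ is an isomorphism of probability spaces. It was shown in \cite{ow} that the first two layers have a Markov evolution in time, and the same was conjectured for the first $n$ layers; the missing regularity was supplied in \cite{lw}. For the full sequence of layers, Theorem~\ref{main} gives more than the Markov property: $\mathbf u_t$ determines $\mathbf u_s$ for all $s<t$.

The inverse map is explicit. For $b<y$ define
\begin{equation}\label{T}
T_n(a,b;y)=u(t,a,y)\int_{b<y_n<\dots<y_1<y}\ \prod_{k=1}^n\frac{u_{k+1}(t,a,y_k)}{u_k(t,a,y_k)}\,dy_k .
\end{equation}
Up to a factor not depending on $y$, this is the partition function of a semi-discrete polymer whose environment is formed by the first $n+1$ layers.

\begin{thm}\label{inv}
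Fix $0\le s<t$ and put $a_n=-\sqrt{nst/(t-s)}$. Almost surely, the following holds for every $\rho>0$ if $s>0$, and for every $\rho>u(t,0,1)/u(t,0,0)$ if $s=0$. For all large $n$ there exists $b_n<0$ with $T_n(a_n,b_n;1)=\rho\,T_n(a_n,b_n;0)$, and for any such choice
$$\lim_{n\to\infty}\frac{T_n(a_n,b_n;y)}{T_n(a_n,b_n;0)}=\frac{u(s,z;t,y)}{u(s,z;t,0)},\qquad y\in\R,$$
where $z$ is the unique solution of $u(s,z;t,1)=\rho\,u(s,z;t,0)$.
\end{thm}

The point $z$ and the normalisation can be read from the behaviour of the limit as $y\to\infty$. The case $s=0$ therefore produces $u(t,\cdot,\cdot)$ from $\mathbf u_t$, and with it the layers started from any point $a$. The case $s>0$ then produces the Green's function from every interior point of the strip, and this determines the noise.

The argument is essentially deterministic, and it also applies when $\dot W$ is replaced by a function $\phi$. In that case, as in \cite{ow}, $Z_n^\phi/p^n$ is the expectation of $\exp(\sum_i\int_0^t\phi(r,B^i_r)dr)$ over $n$ non-intersecting bridges $B^i$.

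\begin{thm}\label{smooth}
The map $\phi\mapsto(Z_n^\phi(t,0,\cdot),\ n\ge1)$ is injective on the space of continuous functions on $[0,t]\times\R$ which vanish at infinity.
\end{thm}

Some such condition at infinity is needed, since adding to $\phi$ a function of time with integral zero does not change the $Z_n^\phi$.

For the second property of RSK, set
\begin{equation}\label{HX}
H_k(y)=\log u_k(t,0,y)+\log\big(t^{1-k}(k-1)!\big),\qquad X_k(y)=H_k(y)+y^2/2t .
\end{equation}
Nica \cite{nica} proved that $H$ is the KPZ line ensemble of Corwin and Hammond \cite{ch}. Its Gibbs property gives a Markov property in $y$ for finitely many layers, conditionally on the next layer. This leaves open the possibility that information passes between $P$ and $Q$ through layers of arbitrarily high index. We show that it does not.

\begin{thm}\label{markov}
The process $(X(y),\ y\in\R)$ is a stationary, reversible diffusion in $\R^\N$; by a diffusion we mean a time-homogeneous strong Markov process with continuous paths. In particular, $P$ and $Q$ are conditionally independent and identically distributed given $\mathbf u_t(0)$.
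\end{thm}

We obtain the transition law as a limit of finite Gibbs measures. We do not give a closed formula for the generator. The Gibbs property also shows that Theorem~\ref{main} is sharp: if any one layer is withheld on any open interval, its conditional law there is non-degenerate, so the remaining data do not determine the noise.

The closest earlier results are as follows. Wu \cite{wu1,wu2} proved that the kernel $u(t,\cdot,\cdot)$, or KPZ sheet, can be obtained from the line ensemble. Her formula corresponds to the case $s=0$ of Theorem~\ref{inv}, with $b_n=-nt/z$. Dauvergne and Syed \cite{ds2} recently found a series representation of the sheet, in a different coupling. These results concern the kernel from time $0$ to time $t$; the new content of Theorems~\ref{main} and \ref{inv} is the recovery of everything in between. At zero temperature, Dauvergne and Vir\'ag \cite{dv} proved that the directed landscape on a strip is a function of the Airy line ensemble. Their proof passes through multi-path Busemann functions, and their inverse on the strip is not fully explicit.

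From \cite{dv} we take the idea of using a large bundle of paths as a barrier which forces one further path through a chosen point. We implement it differently. By total positivity, $T_n$ is approximated by the partition function of a \emph{single} polymer kept to the right of a continuous curve, namely a nodal line of a solution of \eqref{she}. Crude asymptotics for $T_n$ then show that this curve is a thin spike with its tip at time $s$, and the equation for $b_n$ places the tip at $z$.

Section 2 collects the properties of the Green's function which we need. In Section 3 we relate $T_n$ to nodal lines, and in Section 4 we prove the inversion formula in a fixed environment. Theorems~\ref{main}--\ref{smooth} are deduced in Section 5. Section 6, which is independent of Sections 3--5, contains the proof of Theorem~\ref{markov}.

\section{The Green's function and the continuum polymer}

\subsection*{Known results}
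Write $\Delta(\x)=\prod_{i<j}(x_i-x_j)$ and $\1=(1,\dots,1)$. Almost surely, the Green's function has the following properties, for times in $[0,t]$.

\begin{enumerate}
\item[(U1)] It is continuous, satisfies the Chapman--Kolmogorov equations, and for some $\kappa<\infty$
$$\kappa^{-1}(1+|x|+|y|)^{-\kappa}\le\frac{u(s,x;r,y)}{p(r-s,x,y)}\le\kappa(1+|x|+|y|)^{\kappa}$$
for all $s<r$ and all $x,y$.
\item[(U2)] $\det[u(s,x_i;r,y_j)]>0$ whenever $s<r$, $x_1>\dots>x_n$ and $y_1>\dots>y_n$.
\item[(U3)] For each $n$, the function $M_n(\x,\y)=\det[u(t,x_i,y_j)]_{i,j=1}^n/\Delta(\x)\Delta(\y)$ extends to a continuous, strictly positive function on $\R^n\times\R^n$. Moreover $M_n(a\1,y\1)=c_{n,t}Z_n(t,a,y)$, where $c_{n,t}>0$ is a deterministic constant.
\end{enumerate}
Properties (U1) and (U2) are proved in \cite{ajrs}; the growth bound is Corollary 3.10 there. Property (U3) is the main result of \cite{lw}, combined with the Karlin--McGregor formula of \cite{ow}. Note that $M_n$ is symmetric in $\x$ and in $\y$.

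We also use three facts about the processes \eqref{HX}. The process $X$ is stationary, and its law is invariant under $y\mapsto-y$, by the symmetries of white noise.

\begin{enumerate}
\item[(H1)] \cite{ch,nica} Given the values of $H$ outside $\{1,\dots,n\}\times(y_-,y_+)$, the law of $H_1,\dots,H_n$ on $[y_-,y_+]$ is that of independent standard Brownian bridges with the given endpoints, weighted by $\exp(-\sum_{k=1}^n\int_{y_-}^{y_+}e^{H_{k+1}-H_k}dy)$.
\item[(H2)] \cite{wu2} There are $C,c>0$ such that, for every $k$, every bounded interval $I$ and every $\theta>0$,
$$\P\Big(\sup_{y,y'\in I}|X_k(y)-X_k(y')|>\theta\sqrt{|I|}\Big)\le Ce^{-c\theta^2}.$$
This is contained in Wu's uniform Brownian modulus of continuity.
\item[(H3)] \cite{ds1} $\E\,e^{H_{k+1}(y)-H_k(y)}=k/t$ for all $k$ and $y$.
\end{enumerate}

\subsection*{Polymers with a barrier}
From here until the end of Section 4, $u$ is a fixed, non-random kernel satisfying (U1)--(U3), and $Z_n$ is defined by (U3). For $r<t$ put
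$$\rho_r(z)=u(r,z;t,1)/u(r,z;t,0).$$
By (U2) this is strictly increasing in $z$. By (U1), uniformly in $r$,
\begin{equation}\label{rho}
\log\rho_r(z)=\frac{2z-1}{2(t-r)}+O(\log(2+|z|)).
\end{equation}
Hence $\rho_r$ is a homeomorphism of $\R$ onto $(0,\infty)$.

Let $\Q_{x,y}$ be the polymer measure \cite{akq,ajrs} on paths $\pi$ from $(0,x)$ to $(t,y)$. Under it, $(\pi(r_1),\dots,\pi(r_k))$ has density
$$u(0,x;r_1,z_1)\,u(r_1,z_1;r_2,z_2)\cdots u(r_k,z_k;t,y)/u(t,x,y).$$

\begin{lem}\label{paths}
The measure $\Q_{x,y}$ is carried by continuous paths. For each $R$, $\Q_{x,x}(\min\pi\ge R)\to1$ as $x\to\infty$.
\end{lem}
\begin{proof}
By (U1), the density of $(\pi(r),\pi(r'))$ at $(z,z')$ is at most $\kappa^4(1+|x|+|y|+|z|+|z'|)^{4\kappa}$ times the corresponding density for a Brownian bridge. Hence the $m$th absolute moment of $\pi(r)-\pi(r')$ is at most $C|r-r'|^{m/2}$, and for $y=x$ we may take $C=C_m(1+|x|)^{4\kappa}$. Kolmogorov's criterion gives continuity. For $y=x$ and $m>2$ it also bounds the $m$th moment of $\sup|\pi-x|$ by $C'_m(1+|x|)^{4\kappa}$. Now take $m>4\kappa$ and apply Markov's inequality.
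\end{proof}

For a continuous function $\gamma:[0,t]\to\R$, define
$$u^\gamma(x,y)=u(t,x,y)\,\Q_{x,y}(\pi\ge\gamma\text{ on }[0,t]).$$
For non-negative functions $F,G$ on $\R$, write $F\preceq G$ if $F(y')G(y)\le F(y)G(y')$ for all $y<y'$. This relation is preserved by each of the following operations:
\begin{itemize}
\item multiplying $F$ and $G$ by the same non-negative function;
\item multiplying $G$ alone by the indicator of a half-line $[c,\infty)$;
\item applying to both a non-negative kernel whose $2\times2$ minors are non-negative (by the Cauchy--Binet formula).
\end{itemize}

\begin{lem}\label{order}
\textup{(a)} If $x\le x'$, then $u^\gamma(x,\cdot)\preceq u^\gamma(x',\cdot)$.

\textup{(b)} If $0\le r<t$ and $z\le\gamma(r)$, then $u(r,z;t,\cdot)\preceq u^\gamma(x,\cdot)$ for every $x$.
\end{lem}
\begin{proof}
First impose the condition $\pi\ge\gamma$ only at finitely many times $r_i$, which include $0$, $t$ and, for (b), $r$. The resulting function of $y$ is obtained from $\delta_x$ by alternately multiplying by the indicator of $[\gamma(r_i),\infty)$ and applying $u(r_i,\cdot\,;r_{i+1},\cdot)$.

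In (a), the two functions are ordered after the first step, by (U2), and they remain so. In (b), the measure obtained at time $r$ is carried by $[z,\infty)$. By (U2) its image under the next kernel dominates that of $\delta_z$ in the order $\preceq$, and again the order persists. Finally let the set of times increase to a dense set, and use the continuity of $\pi$ and $\gamma$.
\end{proof}

\section{Darboux transformations and nodal lines}

Let $n\ge1$, $x_0>\dots>x_n$ and $y_1>\dots>y_n$. Let $f(r,y)$ be the determinant of the matrix whose $i$th row, $0\le i\le n$, is
$$\big(u(r,x_i,y),\ u(t,x_i,y_1),\ \dots,\ u(t,x_i,y_n)\big).$$
Then $f(r,y)=\sum_ic_i\,u(r,x_i,y)$, where $(-1)^ic_i>0$ by (U2). The next proposition is the basis of the paper. Its proof begins with the classical variation-diminishing argument \cite{karlin}.

\begin{prop}\label{wall}
There is a continuous $\gamma:[0,t]\to\R$, with $\gamma(0)=(x_0+x_1)/2$ and $\gamma(t)=y_1$, such that
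$$f(t,y)=c_0\,u^\gamma(x_0,y)\qquad\text{for all }y>y_1.$$
\end{prop}
\begin{proof}
By (U2), $f(r,\cdot)$ has at most $n$ zeros for each $r\in(0,t]$, and $f(t,\cdot)$ changes sign at each $y_j$. Suppose that $r<t$ and that $f(r,\cdot)$ has $k$ changes of sign, which divide $\R$ into intervals $I_0,\dots,I_k$. Then $f(t,\cdot)=\sum_j\pm w_j$, where
$$w_j(y)=\int_{I_j}|f(r,z)|\,u(r,z;t,y)\,dz .$$
By (U2) and multilinearity, the determinant of $w_0,\dots,w_k$ at any $k+1$ distinct points is non-zero. So $f(t,\cdot)$ has at most $k$ zeros, and therefore $k=n$.

Thus for every $r\in(0,t]$ the function $f(r,\cdot)$ has exactly $n$ zeros, each of them a change of sign. A change of sign persists nearby under a small change of $r$, and there is no room for further zeros. Hence the largest zero $\gamma(r)$ is continuous on $(0,t]$, and $\gamma(t)=y_1$.

Put $m=(x_0+x_1)/2$ and let $\e>0$ be small. For $i\ge1$ and $y\ge m+\e$, (U1) gives
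$$u(r,x_i,y)/u(r,x_0,y)\le C(1+|y|)^{2\kappa}e^{-(x_0-x_1)(y-m)/r}.$$
So $f(r,\cdot)>0$ on $[m+\e,\infty)$ for small $r$. At $y=m-\e$ the term $i=1$ dominates instead, and $f(r,m-\e)<0$ for small $r$. Hence $\gamma(r)\to m$ as $r\downarrow0$.

Now fix $y>y_1$, put $g(r,z)=\sum_i|c_i|u(r,x_i,z)$, and consider the probability measure
$$\mathbf P=g(t,y)^{-1}\sum_i|c_i|\,u(t,x_i,y)\,\Q_{x_i,y}.$$
Let $\sigma=(-1)^i$ on the event $\pi(0)=x_i$. From the finite-dimensional distributions,
$$\mathbf E\big[\sigma\,\big|\,\pi(r'),\ r\le r'\le t\big]=(f/g)(r,\pi(r)),\qquad 0<r\le t .$$
The right-hand side is thus a bounded continuous martingale in reversed time. Let $\tau=\sup\{r:\pi(r)<\gamma(r)\}$, with $\sup\emptyset=0$. This is a stopping time of the right-continuous reversed filtration. On $\{\tau>0\}$ we have $\pi(\tau)=\gamma(\tau)$, so the martingale vanishes at $\tau$. Optional stopping gives $\mathbf E[\sigma;\tau>\delta]=0$ for all $\delta>0$, and hence $\mathbf E[\sigma;\tau>0]=0$.

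The event $\{\tau=0\}$ is the event $\{\pi\ge\gamma\}$, and on it $\pi(0)=x_0$. Therefore
$$f(t,y)=g(t,y)\,\mathbf E\sigma=g(t,y)\,\mathbf P(\pi\ge\gamma)=c_0\,u^\gamma(x_0,y).\qedhere$$
\end{proof}

We next let the points coalesce. The following is a version, for rough kernels, of the Wronskian computation in \cite[Lemma 3.6]{ow}. The Desnanot--Jacobi identity is used for a similar purpose in \cite{ds2}.

\begin{prop}\label{darboux}
As $\x\to a\1$ and $\y\to b\1$, suitable constant multiples of $f(t,\cdot)$ converge to $T_n(a,b;\cdot)$, locally uniformly on $(b,\infty)$. Consequently
\begin{equation}\label{TM}
T_n(a,b;y)=C\,(y-b)^n\,M_{n+1}\big(a\1,(y,b,\dots,b)\big),
\end{equation}
where $C>0$ does not depend on $y$.
\end{prop}
\begin{proof}
Write $\x^k=(x_0,\dots,x_{k-1})$ and $M_0=1$. For $1\le k\le n+1$, $x\in\R$ and $\w\in\R^k$, put
$$\Phi_k(x,\w)=M_k((x,\x^{k-1}),\w)/M_k(\x^k,\w).$$
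The Desnanot--Jacobi identity states that, for $\v\in\R^{k-1}$,
\begin{multline*}
\Phi_k(x,(w,\v))-\Phi_k(x,(w',\v))\\
=(x-x_{k-1})(w-w')\,\frac{M_{k+1}((x,\x^k),(w,w',\v))\,M_{k-1}(\x^{k-1},\v)}{M_k(\x^k,(w,\v))\,M_k(\x^k,(w',\v))}.
\end{multline*}
This holds for distinct arguments, and hence for all arguments by (U3). Since $\Phi_k$ is symmetric in $\w$, it is continuously differentiable in $\w$. For $k\le n$, the function $\varphi_k(x,y)=\Phi_k(x,y\1)$ therefore satisfies
$$\partial_y\varphi_k=(x-x_{k-1})A_k\,\varphi_{k+1},\qquad
A_k(y)=k\,\frac{M_{k+1}(\x^{k+1},y\1)\,M_{k-1}(\x^{k-1},y\1)}{M_k(\x^k,y\1)^2}.$$

Put $D_k=A_k^{-1}\partial_y$ and $h=f(t,\cdot)/u(t,x_0,\cdot)=\sum_ic_i\varphi_1(x_i,\cdot)$. Since $\varphi_{n+1}(x_n,\cdot)=1$, the function $D_n\cdots D_1h$ is the positive constant $c'=c_n\prod_{k<n}(x_n-x_k)$. As $h$ has $n$ zeros in $[y_n,y_1]$, Rolle's theorem gives, for each $k\le n$, a zero $\zeta_k\in[y_n,y_1]$ of $D_{k-1}\cdots D_1h$. Thus
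$$h(y)=c'\int_{\zeta_1}^yA_1(w_1)\int_{\zeta_2}^{w_1}A_2(w_2)\cdots\int_{\zeta_n}^{w_{n-1}}A_n(w_n)\,dw_n\cdots dw_1 .$$
In the limit $\zeta_k\to b$. By (U3), $A_k$ converges locally uniformly to a positive constant times $u_{k+1}(t,a,\cdot)/u_k(t,a,\cdot)$. This proves the first claim. The second follows because
$$f(t,y)=\Delta(\x)\Delta(\y)\,M_{n+1}(\x,(y,\y))\prod_j(y-y_j).\qedhere$$
\end{proof}

Extend $T_n(a,b;y)$ by zero to $y\le b$. We will need a further hypothesis:
\begin{enumerate}
\item[(U4)] $\int_{-\infty}^0u_{k+1}(t,0,y)/u_k(t,0,y)\,dy=\infty$ for every $k\ge1$.
\end{enumerate}

\begin{lem}\label{monob}
If $b<b'$, then $T_n(a,b;\cdot)\preceq T_n(a,b';\cdot)$. If \textup{(U4)} holds, then for fixed $n$ we have $T_n(0,b;1)/T_n(0,b;0)\to\rho_0(0)$ as $b\to-\infty$.
\end{lem}
\begin{proof}
We have $T_n=u(t,a,\cdot)J_1$, where $J_{n+1}=1_{(b,\infty)}$ and $J_k(y)=\int_{-\infty}^y(u_{k+1}/u_k)J_{k+1}$. The first claim follows, since $1_{(b,\infty)}\preceq1_{(b',\infty)}$ and the kernel $1_{w<y}$ has non-negative minors.

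For the second, suppose that $J_{k+1}/J_{k+1}(0)\to1$ locally uniformly as $b\to-\infty$, which is true for $k=n$. Then $J_k(0)/J_{k+1}(0)\to\infty$ by (U4) and Fatou's lemma, while $(J_k-J_k(0))/J_{k+1}(0)$ stays locally bounded. Hence $J_k/J_k(0)\to1$ locally uniformly, and we conclude by induction.
\end{proof}

\section{Inversion in a fixed environment}

For a function $F$ with $F(0)>0$, write $\hat F=F/F(0)$. We first describe the effect of a barrier which degenerates to a spike.

\begin{lem}\label{spike}
Let $F_n=u^{\gamma_n}(\xi_n,\cdot)$, where $\gamma_n(t)\to-\infty$, and suppose that $F_n(y)>0$ for $y>\gamma_n(t)$. Put $m_n=\max\gamma_n$.
\begin{enumerate}
\item[(i)] If $m_n\to\infty$, then $\hat F_n(1)\to\infty$.
\item[(ii)] If $m_n\to-\infty$ and $\xi_n\to-\infty$, then $\hat F_n(1)\to0$.
\item[(iii)] Suppose that $m_n\to z\in\R$ and that, for some $s\in[0,t)$ and all small $\delta>0$,
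\begin{equation}\label{S}
\sup\{\gamma_n(r):|r-s|\ge\delta\}\to-\infty .
\end{equation}
If $s>0$, assume that $\xi_n\to-\infty$. If $s=0$, assume that $\xi_n\to0$ and $\gamma_n(0)\to0$. Then $\hat F_n(y)\to u(s,z;t,y)/u(s,z;t,0)$ for all $y$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $r_n$ with $\gamma_n(r_n)=m_n$. In cases (i) and (iii), $r_n<t$ for large $n$.

(i) For each fixed $z$ and all large $n$, Lemma~\ref{order}(b) gives $\hat F_n(1)\ge\inf_r\rho_r(z)$. This tends to infinity with $z$, by \eqref{rho}.

(ii) For each $K$, Lemma~\ref{order}(a) gives, for large $n$,
$$\hat F_n(1)\le u^{\gamma_n}(-K,1)/u^{\gamma_n}(-K,0).$$
The right-hand side converges to $\rho_0(-K)$, which tends to $0$ as $K\to\infty$.

(iii) Fix $y<y'$ and put $L(w)=u(s,w;t,y')/u(s,w;t,y)$. We show that $F_n(y')/F_n(y)\to L(z)$. By \eqref{S}, $r_n\to s$. Applying Lemma~\ref{order}(b) at the point $(r_n,m_n)$, and using the continuity of $u$, we get $\liminf F_n(y')/F_n(y)\ge L(z)$.

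For the upper bound, note that a continuous path with $\pi(s)>z$ satisfies $\pi\ge\gamma_n$ for all large $n$. A path with $\pi(s)<z$ violates this condition at time $r_n$ for all large $n$.

If $s=0$, then $z\ge0$. For $\e>0$ we have $u^{\gamma_n}(z+\e,\cdot)\to u(t,z+\e,\cdot)$ pointwise, and $\xi_n<z+\e$ for large $n$. Lemma~\ref{order}(a) gives $\limsup F_n(y')/F_n(y)\le L(z+\e)$, and we let $\e\downarrow0$.

If $s>0$, bounded convergence gives, for each $K$,
$$u^{\gamma_n}(-K,y)\to G_K(y):=\int_z^\infty u(s,-K,w)\,u(s,w;t,y)\,dw,$$
and likewise at $y'$. Thus $\limsup F_n(y')/F_n(y)\le G_K(y')/G_K(y)$. Bound $G_K(y)$ below by the integral over $[z,z+\e/2]$ and use (U1). This shows that, as $K\to\infty$, the part of $G_K(y')$ coming from $w>z+\e$ is $O(K^{2\kappa}e^{-K\e/2s})\,G_K(y)$. The remaining part is at most $L(z+\e)G_K(y)$, since $L$ is increasing. Let $K\to\infty$ and then $\e\downarrow0$.
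\end{proof}

Fix $s\in[0,t)$, and put $\alpha=\sqrt{st/(t-s)}$ and $a_n=-\alpha\sqrt n$. When $u=p$, the function $T_n(a,b;y)$ is proportional to $(y-b)^np(t,a,y)$. Our only quantitative hypothesis is that this remains true to leading exponential order.
\begin{enumerate}
\item[(U5)] There are numbers $C_n(b)$ such that, for each $K$, uniformly in $-K\sqrt n\le b<y\le K\sqrt n$,
$$\log T_n(a_n,b;y)=C_n(b)+n\log(y-b)-(y-a_n)^2/2t+o(n).$$
\end{enumerate}

\begin{thm}\label{det}
If \textup{(U1)--(U5)} hold, then so does the conclusion of Theorem~\ref{inv}.
\end{thm}
\begin{proof}
Write $T_{n,b}=T_n(a_n,b;\cdot)$. For $\beta>0$ and $\eta>-\beta$ put
$$\Lambda_\beta(\eta)=\frac1{\eta+\beta}-\frac{\eta+\alpha}t .$$
By (U5), if $b=-\beta\sqrt n$, $y/\sqrt n\to\eta>-\beta$ and $y'/\sqrt n\to\eta'>-\beta$, then
\begin{equation}\label{slope}
\log\big(T_{n,b}(y')/T_{n,b}(y)\big)=n\int_\eta^{\eta'}\Lambda_\beta+o(n).
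\end{equation}

Given any sequence $b_n\to-\infty$, Propositions~\ref{wall} and \ref{darboux} provide functions $F_n=u^{\gamma_n}(\xi_n,\cdot)$, positive on $(\gamma_n(t),\infty)$, such that
$$|\log\hat F_n-\log\hat T_{n,b_n}|\le1/n\quad\text{on }[b_n+1,n].$$
We may also arrange that $|\xi_n-a_n|$, $|\gamma_n(0)-a_n|$ and $|\gamma_n(t)-b_n|$ are at most $1/n$. In each step below, $F_n$, $\gamma_n$ and $m_n=\max\gamma_n$ refer to the sequence $b_n$ under discussion.

\emph{Step 1.} Suppose that $b_n\le-\beta\sqrt n$ for large $n$. Suppose also that along a subsequence $r_n\to r$ and $\gamma_n(r_n)\ge-R$, for some constant $R$. We claim that $r<t$ and
\begin{equation}\label{tangent}
\Lambda_\beta(\eta)\ge-\frac{\eta}{t-r}\qquad\text{for all }\eta>-\beta .
\end{equation}
Indeed, $r_n<t$ for large $n$, and $u(r_n,-R;t,\cdot)\preceq F_n$ by Lemma~\ref{order}(b). For $-\beta<\eta<\eta'$, we use (U1) on the left, and Lemma~\ref{monob} with \eqref{slope} on the right, to obtain
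$$\frac{n(\eta^2-\eta'^2+o(1))}{2(t-r_n)}-O(\log n)\le\log\frac{F_n(\eta'\sqrt n)}{F_n(\eta\sqrt n)}\le n\int_\eta^{\eta'}\Lambda_\beta+o(n).$$
Taking $\eta'<0$ shows that $r<t$. Dividing by $n$, passing to the limit and letting $\eta'\downarrow\eta$ gives \eqref{tangent}.

\emph{Step 2.} Let $b_n=-\beta\sqrt n$ with $\alpha\beta>t$. Then $\Lambda_\beta(0)<0$, so Step 1 shows that $m_n\to-\infty$. By Lemma~\ref{spike}(ii), $\hat T_{n,b_n}(1)\to0$.

\emph{Step 3.} Let $b_n=-\beta\sqrt n$ with $\alpha\beta<t$, so that $\Lambda_\beta(0)>0$. We claim that $m_n\to\infty$, and hence that $\hat T_{n,b_n}(1)\to\infty$ by Lemma~\ref{spike}(i).

Otherwise $m_n\le R$ along a subsequence. By Lemma~\ref{paths} we can fix $x\ge1$ such that $u^{\gamma_n}(x,x)\ge u(t,x,x)/2$ along this subsequence. Since $\xi_n\le x$, Lemma~\ref{order}(a) gives, for $\eta>0$ and large $n$,
$$\frac{F_n(\eta\sqrt n)}{F_n(x)}\le\frac{2\,u(t,x,\eta\sqrt n)}{u(t,x,x)}\to0 .$$
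But for small $\eta$ the left-hand side tends to infinity, by \eqref{slope}. This is a contradiction.

\emph{Step 4.} The ratio $\hat T_{n,b}(1)$ is continuous and non-decreasing in $b<0$. For large $n$ it takes values above $\rho$, by Step 3. It also takes values below $\rho$, by Step 2 if $s>0$ and by Lemma~\ref{monob} if $s=0$. So the equation $\hat T_{n,b_n}(1)=\rho$ has a solution. From now on $b_n$ is any such solution.

Put $\beta_*=t/\alpha\in(0,\infty]$. For every $\beta<\beta_*$, Step 3 and monotonicity show that $b_n\le-\beta\sqrt n$ for large $n$. Suppose that $\gamma_n(r_n)$ is bounded below along a subsequence with $r_n\to r$. Letting $\beta\uparrow\beta_*$ in \eqref{tangent}, we get
$$\Lambda_{\beta_*}(\eta)\ge-\eta/(t-r)$$
in a neighbourhood of $\eta=0$, where $\Lambda_\infty(\eta)=-\eta/t$. Both sides vanish at $0$, so their derivatives agree there. Since
$$\Lambda_{\beta_*}'(0)=-\frac{\alpha^2}{t^2}-\frac1t=-\frac1{t-s},$$
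it follows that $r=s$. This proves \eqref{S}.

Finally, $\hat F_n(1)\to\rho\in(0,\infty)$. Hence $m_n$ is bounded above, by Lemma~\ref{spike}(i). It is bounded below, by Lemma~\ref{spike}(ii) if $s>0$, and because $\gamma_n(0)\to0$ if $s=0$. If $z'$ is a limit point of $m_n$, Lemma~\ref{spike}(iii) with $y=1$ shows that $\rho_s(z')=\rho$, so $z'=z$. Thus $m_n\to z$, and Lemma~\ref{spike}(iii) completes the proof.
\end{proof}

The normalisation is recovered from one last hypothesis.
\begin{enumerate}
\item[(U6)] For all rational $s\in[0,t)$ and $z$, $\displaystyle\lim_{L\to\infty}\frac1L\int_0^L\frac{u(s,z;t,y)}{p(t-s,z,y)}\,dy=1$.
\end{enumerate}

\begin{cor}\label{recover}
Suppose that $u$ and its spatial reflection satisfy \textup{(U1)--(U4)}, \textup{(U6)}, and \textup{(U5)} for all rational $s$. Then $u(\cdot,\cdot\,;t,\cdot)$ is obtained from $(Z_n(t,0,\cdot),\ n\ge1)$ by a measurable procedure which does not depend on $u$.
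\end{cor}
\begin{proof}
Let $s$ be rational, and suppose that the functions $Z_k(t,a_n,\cdot)$ are known for all $k$ and $n$. For each rational $\rho$ allowed in Theorem~\ref{inv}, take $b_n$ to be the largest solution. Theorem~\ref{det} then yields the function $V(y)=u(s,z;t,y)/u(s,z;t,0)$, where $z=\rho_s^{-1}(\rho)$. By (U1),
$$z=\lim_{y\to\infty}\Big(\frac y2+\frac{t-s}{y}\log V(y)\Big),$$
so $z$ is known as well. These points are dense in $\R$ if $s>0$, and in $(0,\infty)$ if $s=0$. By continuity we obtain $u(s,z;t,\cdot)/u(s,z;t,0)$ for all rational $z$ in this range, and (U6) then gives $u(s,z;t,0)$.

Apply this first with $s=0$, for which $a_n=0$, to $u$ and to its reflection. This gives $u(t,\cdot,\cdot)$, and hence by (U3) all the functions $Z_k(t,a,\cdot)$. Then apply it for every rational $s>0$, and use continuity.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{inv} and \ref{smooth}}

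\begin{proof}[Proof of Theorem~\ref{inv}]
We check (U4) and (U5) in the white noise setting. The integrand in (U4) is a strictly positive stationary process, so (U4) holds by the ergodic theorem.

For (U5), put $\bar h_k(y)=\log[u_k(t,a_n,y)/p(t,a_n,y)]$. Up to an additive constant, this process has the law of $X_k(\cdot-a_n)$. With $y_0=y$ and $y_{n+1}=b$, formula \eqref{T} reads
$$T_n(a_n,b;y)=p(t,a_n,y)\,e^{\bar h_{n+1}(b)}\int_{b<y_n<\dots<y_1<y}\exp\Big(\sum_{k=1}^{n+1}\big[\bar h_k(y_{k-1})-\bar h_k(y_k)\big]\Big)dy_1\cdots dy_n .$$
Let $\omega_n$ be the largest oscillation of any of $\bar h_1,\dots,\bar h_{n+1}$ over a subinterval of $[-K\sqrt n,K\sqrt n]$ of length $n^{-1/2}$. By (H2) and a union bound,
$$\P(\omega_n>\e)\le C_Kn^2e^{-c'\e^2\sqrt n},$$
so $\omega_n\to0$ almost surely. The sum in the exponent is at most
$$\omega_n\sum_{k=1}^{n+1}\big(1+\sqrt n\,(y_{k-1}-y_k)\big)\le\omega_n(n+1+2Kn)=o(n)$$
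in absolute value, and the domain of integration has volume $(y-b)^n/n!$. This proves (U5), by the method used for a similar estimate in \cite{wu1}. Now apply Theorem~\ref{det}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\mathcal G$ be the $\sigma$-field generated by the $Z_n(t,0,y)$. By \eqref{Zn} it is contained in that of the noise on $[0,t]\times\R$.

To check (U6), consider the shears $(r,x)\mapsto(r,x+\nu(r-s))$. They preserve white noise, and they act on the mean-one process $y\mapsto u(s,z;t,y)/p(t-s,z,y)$ by translation \cite{ajrs}. Their action on the noise in $(s,t)\times\R$ is mixing, because any two compact subsets of this strip are disjoint once one of them has been sheared far enough. So (U6) follows from the ergodic theorem. The reflected kernel has the same law as $u$. By Corollary~\ref{recover}, the field
$$v(r,z)=u(t-r,z;t,0),\qquad 0<r\le t,$$
is therefore $\mathcal G$-measurable.

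This field solves \eqref{she} driven by the time-reversed noise $\tilde W$. For $\psi\in C_c^\infty(\R)$ and $0<r_1<r_2\le t$,
$$\int_{r_1}^{r_2}\!\!\int\psi\,v\,d\tilde W=\int\psi\,\big(v(r_2,\cdot)-v(r_1,\cdot)\big)dz-\frac12\int_{r_1}^{r_2}\!\!\int\psi''v\,dz\,dr .$$
By approximation, $\int_\Gamma v\,d\tilde W$ is $\mathcal G$-measurable for every compact rectangle $\Gamma\subset(0,t)\times\R$.

Let $\varphi$ be continuous with compact support in $(0,t)\times\R$. Cover its support by a fine grid of rectangles $\Gamma_j$, and let $q_j$ be a point on the earlier edge of $\Gamma_j$. Since $v$ is continuous, strictly positive and adapted,
$$\sum_j\frac{\varphi(q_j)}{v(q_j)}\int_{\Gamma_j}v\,d\tilde W\longrightarrow\int\varphi\,d\tilde W$$
in probability as the mesh tends to zero. Hence the noise is $\mathcal G$-measurable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
Let $u$ be the Feynman--Kac kernel of $\phi$. Then $\log(u/p)$ is bounded, which gives (U1). Since $\phi$ vanishes at infinity, $u(s,z;t,y)/p(t-s,z,y)\to1$ as $y\to\infty$, which gives (U6). The Karlin--McGregor formula \cite[Proposition 3.2]{ow}, which holds for bounded continuous potentials, gives (U2) and
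\begin{equation}\label{FK}
M_n(\x,\y)=q_n(\x,\y)\,\E\exp\Big(\sum_i\int_0^t\phi(r,B^i_r)\,dr\Big).
\end{equation}
Here $q_n$ is the value of $M_n$ for $\phi=0$, and the $B^i$ are non-intersecting bridges from $\x$ to $\y$. The transition densities of Dyson's Brownian motion are continuous and positive up to the boundary \cite[Lemma 2.1]{ow}. Hence so is $q_n$, and the law of $B$ on $[\delta,t-\delta]$ is continuous in $(\x,\y)$ in total variation. So \eqref{FK} extends to the boundary and gives (U3). It also shows that $u_{k+1}/u_k$ is bounded below, which gives (U4).

The function $q_{n+1}(a\1,\y)$ is a constant times $\prod_ip(t,a,y_i)$. By \eqref{TM}, \eqref{FK} and the inequality $\E e^{-S}\ge1/\E e^S$, (U5) will follow if we show that
$$\log\E e^S=o(n),\qquad S=\sum_i\int_0^t|\phi(r,B_r^i)|\,dr,$$
uniformly over bridges from $a\1$ to $(y,b,\dots,b)$.

Given $\e>0$, choose a bounded interval $I$ outside which $|\phi|\le\e$, and let $N_r$ be the number of the $B_r^i$ in $I$. Then
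$$S\le C\e n+\|\phi\|_\infty\int_\e^{t-\e}N_r\,dr,$$
with $C$ independent of $\e$. The $B^i$ are the eigenvalues of a Hermitian Brownian bridge. At time $r$ this matrix is the sum of $\sqrt{r(t-r)/t}$ times a GUE matrix, a scalar matrix, and a matrix of rank one. By interlacing, for $\e\le r\le t-\e$ we have $N_r\le1+N'_r$, where $N_r'$ counts GUE eigenvalues in a deterministic interval of length at most $C_\e$.

The GUE one-point density is uniformly $O(\sqrt n)$, and $N_r'$ has the law of a sum of independent Bernoulli variables \cite{hkpv}. Hence $\log\E e^{\theta N'_r}\le(e^\theta-1)\E N_r'=O(\sqrt n)$ for fixed $\theta>0$. Jensen's inequality in $r$ now gives $\log\E e^S\le C\e n+O(\sqrt n)$, as required.

By Corollary~\ref{recover}, the $Z_n^\phi(t,0,\cdot)$ determine $v(s,z)=u(s,z;t,0)$. This function is positive and satisfies $\partial_sv+\frac12\partial_z^2v+\phi v=0$ in the sense of distributions, so it determines $\phi$.
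\end{proof}

\section{On the evolution of the layers in the space variable}

To prove Theorem~\ref{markov}, we show that a Gibbs measure on a large domain to the right of the origin is insensitive to its boundary data, apart from the values at the origin. We absorb the other boundary data in two deformations. One is a small linear tilt. The other is a shift which varies slowly with the layer, as in Pfister's proof of the Mermin--Wagner theorem \cite{pf}. By (H2), the $k$th layer is controlled by the tilt beyond a distance of order $\log k$. By (H3), the shift then has small cost, because $\sum1/(k\log k)$ diverges.

A configuration is a sequence $g=(g_k)$ of continuous functions on $[0,\infty)$. Fix $F:g\mapsto[0,1]$, a non-decreasing Lipschitz function of finitely many values $g_k(y_i)$, with $k\le k_0$ and $y_i>0$. Given $n\ge k_0$ and $\max_iy_i<L_1\le L_2\le\cdots$, put
$$D=\{(k,y):k\le n,\ 0<y<L_k\},\qquad\cE(h)=\sum_{k=1}^n\int_0^{L_{k+1}}e^{h_{k+1}-h_k}\,dy .$$
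Let $\nu^g$ be the law of the configuration which agrees with $g$ off $D$ and consists of independent Brownian bridges on $D$. Let $\mu^g$ be the probability measure proportional to $e^{-\cE}\nu^g$, and put $G(g)=\mu^g(F)$. Write $\ell$ for the configuration $\ell_k(y)=y$.

\begin{lem}\label{gibbs}
\textup{(a)} If $g\le g'$ at all $(k,y)\notin D$ with $k\le n+1$, then $G(g)\le G(g')$.

\textup{(b)} $|G(g\pm\e\ell)-G(g)|\le C_F\e$, where $C_F$ depends only on $F$.

\textup{(c)} Let $v=(v_k)$ be constants with $v_k=0$ for $k\le k_0$. Then
$$G(g+v)-G(g-v)\le\sqrt{2\mu^g(\Theta)},$$
where
$$\Theta(h)=\sum_{k=1}^n\big(\cosh(v_{k+1}-v_k)-1\big)\int_0^{L_{k+1}}e^{h_{k+1}-h_k}\,dy .$$
\end{lem}
\begin{proof}
Replace the integrals in $\cE$ by Riemann sums on a grid which contains $0$, the $y_i$ and $L_1,\dots,L_{n+1}$. The grid values then have a density proportional to $e^{-U}$, where $U$ is a sum of convex functions of differences of two values, interior or boundary. Such a $U$ is submodular and convex, jointly in the interior and boundary values.

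Submodularity gives (a) for the discretised measure, by the Holley--Preston inequality \cite{preston}. Convexity shows, by Pr\'ekopa's theorem \cite{prekopa}, that the discretised version of
$$\mathcal Z(v)=\int e^{-\cE(h+v)}\,\nu^g(dh)$$
is log-concave in $v$. Both statements pass to the limit by bounded convergence. (For rectangular domains, (a) is the monotonicity of \cite{ch}.)

Adding $\e\ell$ does not change $\cE$, so it maps $\mu^g$ to $\mu^{g+\e\ell}$. This gives (b).

For (c), note that $F(h\pm v)=F(h)$. Hence $G(g\pm v)=\mu^g(FY_\pm)$, where
$$Y_\pm(h)=e^{\cE(h)-\cE(h\pm v)}\,\mathcal Z(0)/\mathcal Z(\pm v)$$
are probability densities with respect to $\mu^g$. Since $\mathcal Z(v)\mathcal Z(-v)\le\mathcal Z(0)^2$, we have $\sqrt{Y_+Y_-}\ge e^{-\Theta}\ge1-\Theta$. By the Cauchy--Schwarz inequality,
$$\mu^g\big(F(Y_+-Y_-)\big)\le\tfrac12\mu^g|Y_+-Y_-|\le\Big(1-\mu^g\big(\sqrt{Y_+Y_-}\big)^2\Big)^{1/2}\le\sqrt{2\mu^g(\Theta)}.\qedhere$$
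\end{proof}

Let $\cH_y=\sigma(X(y'),\ y'\le y)$. For a random point $\tau$ and for $\lambda\in\R^\N$, define configurations
$$H^\tau_k(y)=X_k(\tau+y)-y^2/2t,\qquad g^\lambda_k(y)=\lambda_k-y^2/2t .$$

\begin{prop}\label{approx}
For all $\delta,T>0$ there is a bounded continuous function $\Psi$ on $\R^\N$ such that
$$\E\big|\E[F(H^\tau)\mid\cH_\tau]-\Psi(X(\tau))\big|\le\delta$$
for every stopping time $\tau$ which takes finitely many values, all in $[-T,T]$.
\end{prop}
\begin{proof}
We take $\Psi(\lambda)=G(g^\lambda)$, for a domain $D$ to be chosen. This is a continuous function of $\lambda_1,\dots,\lambda_{n+1}$.

The configuration $H^\tau$ differs from $H(\tau+\cdot)$ by an affine function common to all layers. Apply (H1) on each event $\{\tau=y_0\}$, to the rectangle $\{1,\dots,n\}\times(y_0,y_0+L_{n+1})$, and condition further on the part of this rectangle outside the translate of $D$. We find that, given $\cH_\tau$ and the values of $H^\tau$ off $D$, the law of $H^\tau$ is $\mu^{H^\tau}$. It therefore suffices to make $\E|G(H^\tau)-G(g^{X(\tau)})|$ at most $\delta$.

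Fix $\e>0$. The difference of the two configurations is $d_k(y)=X_k(\tau+y)-X_k(\tau)$. For $L\ge T$, applying (H2) to the intervals $[-2^jL,3\cdot2^jL]$ gives
\begin{equation}\label{dk}
\P\big(|d_k(y)|>\e y\text{ for some }y\ge L\big)\le C\sum_{j\ge0}e^{-c\e^22^jL/4}.
\end{equation}
Take $L_k=A\log(k+1)$. Choose $A$ so large that $L_1>\max(T,\max_iy_i)$, and that the right-hand sides of \eqref{dk} for $L=L_1,L_2,\dots$ sum to at most $\e$. By (H2), and \eqref{dk} with $L=L_1$, there is also a constant $B$, independent of $n$ and $\tau$, such that
$$\P\big(|d_{n+1}(y)|\le\e y+B\text{ for all }y\ge0\big)\ge1-2\e .$$

Put $S_n=\sum_{k=k_0}^n1/(kL_{k+1})$, and note that $S_n\to\infty$. Define $v_k=0$ for $k\le k_0$, and
$$v_{k+1}-v_k=\frac{B}{S_n\,kL_{k+1}}\qquad(k_0\le k\le n).$$
Then $v_{n+1}=B$; later entries play no role. Since $d_k(0)=0$, with probability at least $1-3\e$ we have
$$H^\tau-v-\e\ell\le g^{X(\tau)}\le H^\tau+v+\e\ell$$
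at all $(k,y)\notin D$ with $k\le n+1$. On this event, Lemma~\ref{gibbs}(a) and (b) show that both $G(H^\tau)$ and $G(g^{X(\tau)})$ lie between $G(H^\tau-v)-C_F\e$ and $G(H^\tau+v)+C_F\e$. By Lemma~\ref{gibbs}(c) and Jensen's inequality,
$$\E\big|G(H^\tau)-G(g^{X(\tau)})\big|\le(3+2C_F)\e+\sqrt{2\,\E\,\Theta(H^\tau)} .$$

For large $n$ all increments of $v$ are at most $1$, and $\cosh x-1\le x^2$ for $|x|\le1$. So by (H3),
$$\E\,\Theta(H^\tau)\le\sum_{k=k_0}^n(v_{k+1}-v_k)^2\,(2T+L_{k+1})\,\frac kt\le\frac{3B^2}{tS_n}.$$
Choose first $\e$ small and then $n$ large. Neither choice depends on $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{markov}]
Let $\Psi_j$ be given by Proposition~\ref{approx} with $\delta=2^{-j}$ and $T=j$. Let $\tau$ be a bounded stopping time of $(\cH_{y+})$, and let $Y$ be $\cH_{\tau+}$-measurable with $|Y|\le1$. The times $\tau_i=2^{-i}(\lfloor2^i\tau\rfloor+1)$ are stopping times of $(\cH_y)$ with finitely many values, and $Y$ is $\cH_{\tau_i}$-measurable. Hence, for all large $j$ and all $i$,
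$$\big|\E\big[Y\big(F(H^{\tau_i})-\Psi_j(X(\tau_i))\big)\big]\big|\le2^{-j}.$$
Since $F$, $\Psi_j$ and the paths of $X$ are continuous, we may let $i\to\infty$. Taking the supremum over $Y$ gives
$$\E\big|\E[F(H^\tau)\mid\cH_{\tau+}]-\Psi_j(X(\tau))\big|\le2^{-j}.$$
Thus, with $\Psi_F=\limsup_j\Psi_j$, which does not depend on $\tau$,
$$\E[F(H^\tau)\mid\cH_{\tau+}]=\Psi_F(X(\tau))\quad\text{almost surely}.$$

The functions $F$ under consideration are closed under products and generate the Borel $\sigma$-field on configurations. By the monotone class theorem, such a representation holds for every bounded measurable $F$. It extends to finite stopping times by localisation. This is the time-homogeneous strong Markov property.

Reversibility follows from stationarity and the reflection symmetry of $X$. The Markov property at $\tau=0$ shows that $P$ and $Q$ are conditionally independent given $\mathbf u_t(0)$, and by reflection they have the same conditional law.
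\end{proof}

\end{document}
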